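\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Rh{\widehat{\mathbb R}^d}
\def\D{{\cal D}}
\def\LL{{\cal L}}
\def\HH{{\mathfrak H}}
\def\KK{{\mathfrak K}}
\def\tr{{\rm Tr}\,}
\def\Lip{{\rm Lip}}
\def\dist{{\rm dist}}

\begin{document}
\title{The Limit Laws of Determinantal Random Point Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We find, in every dimension, all generalized random processes that are limits
of centered determinantal random point fields with Hermitian kernels. The answer
is a L\'evy--Khintchine formula with a Gaussian, a Poisson and a Szeg\H{o} term.
There is exactly one constraint: the Szeg\H{o} term must bound a surface of
integer multiplicity, and the Gaussian term must dominate this surface.
\end{abstract}

\section{Introduction and Formulation of Results}

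Consider a Radon measure $\mu$ on a second countable, locally compact Hausdorff
space $E$, and a Hermitian locally trace class operator $0\le K\le 1$ on
$L^2(E,\mu)$. They define a random point field $(x_i)$ with correlation functions
$\det(K(x_i,x_j))$, see [So1]. To observe it on a large scale we fix a measurable
map $\iota:E\to\R^d$, for instance $\iota(x)=x/L$. We assume that the mean number
of particles sent to any compact set is finite. For $f$ in the space $\D$ of real
smooth compactly supported functions on $\R^d$ put
$$\xi(f)=\sum_i f(\iota x_i)-{\bf E}\sum_i f(\iota x_i).$$
We call $\xi$ a {\it determinantal field}. A {\it determinantal limit} is a limit,
in the sense of finite-dimensional distributions, of determinantal fields
$\xi_n$. All of $E,\mu,K,\iota$ may depend on $n$ in an arbitrary way. Our aim is
to list the determinantal limits.

The regime of growing variance is well understood. A Central Limit Theorem was
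proved there for particle numbers by Costin and Lebowitz [CL] and Soshnikov
[So2], and for general linear statistics, under a growth condition, in [So3].
Deleporte and Lambert [DL1] showed that for bounded test functions divergence of
the variance is enough. Thus division by constants tending to infinity produces
only Gaussian limits (this also follows from (8) below), and for that reason
we do not normalize.

When the variance stays bounded, the limit has been computed for particular
classes of kernels. The sine kernel gives the Gaussian process with spectral
density $|k|$ (Spohn [Sp], see also Theorem 4 of [So3]). The Ginibre ensemble gives
a Gaussian process whose variance is the sum of a Dirichlet integral over the
disc and an $H^{1/2}$ norm on the circle (Rider and Vir\'ag [RV]).
Non-Gaussian limits occur for matrix models with several cuts ([P], [Sh]) and
in the crossover to Poisson statistics ([JL]). The result closest to ours is due
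to Breuer and Duits [BD]. For ensembles on the line with a banded recurrence
matrix, they expressed subsequential limits through a regularized determinant built
from a right limit of that matrix. We assume no such structure.

The answer has three ingredients. Let $\Rh=\R^d\cup\{\infty\}$, let test
functions vanish at $\infty$, and write $\Delta f(x,y)=f(y)-f(x)$.

The first ingredient is a real symmetric non-negative matrix $a=(a_{jk})$ of
Radon measures on $\R^d$. We write
$a[f]=\sum_{j,k}\int\partial_jf\,\partial_kf\,da_{jk}$.

The second is a measure $\nu$ on $\Rh\times\Rh$, off the diagonal, such that
$\int(\Delta f)^2d\nu<\infty$ for all $f\in\D$.

The third is a 2-summable Fredholm module in the sense of [Co], which we simply
call a {\it module}. It is a triple $M=(\HH,\pi,P)$ consisting of a separable
Hilbert space, the functional calculus $\pi$ of a projection-valued measure on
$\Rh$, and an orthogonal projection $P$ such that $[P,\pi(f)]$ is
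Hilbert--Schmidt for all $f\in\D$. We usually write $f$ for $\pi(f)$. Put
$T(f)=PfP$, acting on $P\HH$, and $H(f)=P^\perp fP$. Define
\begin{equation}
\Lambda_M(f)=\log\det\bigl(T(e^f)e^{-T(f)}\bigr),\qquad
\omega_M(f,h)=\tr[T(f),T(h)].
\end{equation}
The operators $T(f)$ need not be trace class, so $\omega_M$ may be non-zero.

The constraint involves an {\it integer rectifiable 2-current} ([F]). This is an
antisymmetric matrix of Radon measures
$\Sigma_{jk}=\theta\,(\tau_j\tau'_k-\tau_k\tau'_j)\,{\cal H}^2|_S$. Here $S$ is a
Borel subset of a countable union of two-dimensional $C^1$ surfaces,
${\cal H}^2$ is the area, $(\tau,\tau')$ is a measurable orthonormal tangent
frame, and $\theta$ takes positive integer values. We write
$\Sigma(f,h)=\sum_{j,k}\int\partial_jf\,\partial_kh\,d\Sigma_{jk}$.
A triple $(a,\nu,M)$ is {\it admissible} if there is such a current with
\begin{equation}
\omega_M(f,h)=\frac1{2\pi i}\,\Sigma(f,h)\quad\text{for all }f,h\in\D,
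\end{equation}
\begin{equation}
a+\frac{i}{4\pi}\,\Sigma\ \ge\ 0\quad\text{as a Hermitian matrix of measures.}
\end{equation}
Our main result is the following pair of theorems.
\medskip

\noindent{\bf Theorem 1} {\it For every determinantal limit $\xi$ on $\R^d$
there is an admissible triple $(a,\nu,M)$ such that, for all $f\in\D$,}
\begin{equation}
\log{\bf E}\,e^{\xi(f)}=\frac12\,a[f]+\int\bigl(e^{\Delta f}-1-\Delta f\bigr)d\nu
+\Lambda_M(f).
\end{equation}

\noindent{\bf Theorem 2} {\it For every admissible triple there is a
determinantal limit satisfying (4).}
\medskip

\noindent{\bf Remark 1} For $d=1$ admissibility means that $\omega_M=0$. For $d=2$
it means that $2\pi i\,\omega_M(f,h)=\int g\,df\wedge dh$ for an integer-valued
$g\in L^1_{loc}$, and that the density $A$ of the absolutely continuous part of
$a$ satisfies $\sqrt{\det A}\ge|g|/4\pi$. For periodic projections the last
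inequality is known in physics as the bound of the quantum metric by the Chern
number ([Ro], [OF]).
\medskip

\noindent{\bf Example} Let $\gamma$ be a Lipschitz map of the unit circle to
$\R^d$. The {\it loop} $M_\gamma$ is the module on $L^2$ of the circle in which
$\pi(f)$ is multiplication by $f\circ\gamma$ and $P$ projects on the Hardy space.
The operator form of the strong Szeg\H{o} theorem ([HH], [W]) says that
\begin{equation}
2\Lambda_{M_\gamma}(f)=Q_\gamma(f):=\sum_{k\ge1}k\,|\widehat{f\circ\gamma}(k)|^2,
\qquad \omega_{M_\gamma}(f,h)=\frac1{2\pi i}\oint_\gamma f\,dh .
\end{equation}
So (2) says that $\Sigma$ is a surface with boundary $\gamma$. In the limit found
in [RV], $\gamma$ is the unit circle, $\Sigma$ is the disc, and
$a[f]=\frac1{4\pi}\int_{|x|<1}|\nabla f|^2$.
\medskip

For a single linear statistic no constraint remains.
\medskip

\noindent{\bf Theorem 3} {\it Consider sequences of determinantal point fields
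with Hermitian kernels, and uniformly bounded real measurable functions $f_n$ such
that the mean number of particles in $\{f_n\ne0\}$ is finite. The limits in
distribution of $\sum_if_n(x_i)-{\bf E}\sum_if_n(x_i)$ are exactly the random
variables $X$ with
$$\log{\bf E}\,e^{tX}=\frac{\sigma^2t^2}2+\int(e^{tu}-1-tu)\,\lambda(du)
+\log\det\bigl(Pe^{tA}P\,e^{-tPAP}\bigr).$$
Here $\sigma\ge0$, $\lambda$ is a measure on a bounded subset of
$\R\setminus\{0\}$ with a finite second moment, $A$ is a bounded self-adjoint
operator, $P$ is an orthogonal projection, and $[P,A]$ is Hilbert--Schmidt.}
\medskip

The last theorem shows that the constraint does exclude some distributions.
\medskip

\noindent{\bf Theorem 4} {\it Let $\gamma$ be a smooth embedding of the circle in
$\R^d$. The centered Gaussian process with variance $a[f]+Q_\gamma(f)$ is a
determinantal limit if and only if (3) holds for some integer rectifiable
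current with boundary $\gamma$. The least possible value of
$\sum_j a_{jj}(\R^d)$ is ${\rm Area}(\gamma)/2\pi$, where ${\rm Area}(\gamma)$ is
the least mass of such a current.}
\medskip

\noindent{\bf Remark 2} The smallest bulk noise compatible with a given edge is
therefore found by solving the Plateau problem, and the Ginibre ensemble attains
it. The choice $a=0$ gives the limit of the circular ensemble with $\beta=4$
([J]), which is consequently not a determinantal limit.
\medskip

\noindent{\bf Remark 3} The triple in (4) is not unique. We do not determine
all modules for which $\Lambda_M$ is quadratic.
\medskip

Sections 2 and 3 contain the proofs of Theorems 1 and 2, and Section 4 those of
Theorems 3 and 4. The facts from operator theory quoted as (A1)--(A6) are
collected in the Appendix. We write $\|\cdot\|_2$ and $\|\cdot\|_1$ for the
Hilbert--Schmidt and trace norms, and put $|x-\infty|=\infty$.

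\section{Proof of Theorem 1}

The derivative of $T(e^{tf})e^{-tT(f)}$ in $t$ is the trace class operator
$H(e^{tf})^*H(f)e^{-tT(f)}$. Hence the determinant in (1) exists and
\begin{equation}
\Lambda_M(f)=\int_0^1\tr\bigl[T(e^{tf})^{-1}H(e^{tf})^*H(f)\bigr]dt .
\end{equation}
This applies to every real bounded Borel $f$ with $N(f):=\|H(f)\|_2<\infty$.
Estimates similar to (8) and (9) below appear in [DL1], [DL2].
\medskip

\noindent{\bf Lemma 1} {\it Every module has a symmetric measure $J$ on
$\Rh\times\Rh$, off the diagonal, such that
$\|[P,\varphi]\|_2^2=\int|\Delta\varphi|^2dJ$ for all bounded Borel $\varphi$. For
each compact $B\subset\R^d$ there are $\varphi_0,\dots,\varphi_d\in\D$ and $C_B$,
independent of the module, such that
\begin{equation}
\int_{B\times\Rh}\min(1,|x-y|^2)\,dJ\le C_B\sum_jN(\varphi_j)^2 .
\end{equation}
For real $f,h$ bounded by $R$,}
\begin{equation}
|\Lambda_M(f)-\tfrac12N(f)^2|\le C_R\|f\|_\infty N(f)^2,
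\end{equation}
\begin{equation}
|\Lambda_M(f)-\Lambda_M(h)|\le C_R\bigl(N(f)+N(h)\bigr)
\bigl(N(f-h)+\|f-h\|_\infty N(f)\bigr).
\end{equation}

\noindent{\bf Proof} Disjoint compact sets $A,A'\subset\Rh$ are separated by a
test function, so $1_AP1_{A'}$ is Hilbert--Schmidt. The formula
$J(A\times A')=\|1_AP1_{A'}\|_2^2$ thus defines a measure off the diagonal. By inner
regularity, $\|1_A[P,\varphi]1_{A'}\|_2^2=\int_{A\times A'}|\Delta\varphi|^2dJ$ for
all disjoint Borel sets. Take refining finite partitions into sets on which the
oscillation of $\varphi$ tends to zero. The block-diagonal part of $[P,\varphi]$
tends to zero in norm, and the first claim follows.

For (7) take $\varphi_0=\chi$ and $\varphi_j=\chi x_j$, where $\chi=1$ on $B$. If
$x\in B$ and $\chi(y)=0$, then $|\Delta\varphi_0|=1$. If $\chi(y)\ne0$, then
$y_j-x_j=\Delta\varphi_j-y_j\Delta\varphi_0$.

Finally, $N(f)^2=\frac12\int(\Delta f)^2dJ$ for real $f$. So (8) and (9) follow from
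(6) and the bounds $|\Delta(e^f-f)|\le C_R\|f\|_\infty|\Delta f|$ and
$|\Delta(e^f-e^h)|\le C_R(|\Delta(f-h)|+\|f-h\|_\infty|\Delta f|)$.
\hfill$\dashv$
\medskip

A determinantal field gives a module by the usual dilation ([Ly]):
$$\HH=L^2(E)\oplus L^2(E),\quad\pi(f)=(f\circ\iota)\oplus f(\infty),\quad
P=\begin{pmatrix}K&\sqrt{K-K^2}\\ \sqrt{K-K^2}&1-K\end{pmatrix}.$$
Here $T(f)$ is trace class for bounded $f$ with compact support, so $\omega_M=0$.
The formula ${\bf E}\prod_i e^{f(\iota x_i)}=\det(1+(e^{f\circ\iota}-1)K)=\det T(e^f)$
shows that $\log{\bf E}\,e^{\xi(f)}=\Lambda_M(f)$ and ${\rm Var}\,\xi(f)=N(f)^2$.

Now let $\xi_n\to\xi$, and let $M_n$ be the corresponding modules. Suppose that
$N_n(f)\to\infty$ along a subsequence. Then $\xi_n(f)/N_n(f)$ is asymptotically
standard normal by (8), which contradicts tightness. So $N_n(f)$ is bounded for
every $f\in\D$. By (6) all exponential moments of $\xi_n(f)$ are bounded, and
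therefore $\Lambda_{M_n}(f)\to\log{\bf E}\,e^{\xi(f)}$.

In the rest of this section, limits in $n$ are taken along a fixed free
ultrafilter. The next proof uses the description of Dirichlet forms by
derivations, as in [CS].
\medskip

\noindent{\bf Lemma 2} {\it Let $M_n$ be any modules such that $N_n(f)$ is bounded
for each $f\in\D$. There are a module $M$, a measure $\nu$ as in Section 1 and a
non-negative Hermitian matrix $b$ of Radon measures such that, for $f,h\in\D$ and
$\varphi\in\D+\R$,
\begin{equation}
\begin{split}
\lim\tr T_n(\varphi)H_n(f)^*H_n(h)={}&\tr T(\varphi)H(f)^*H(h)
+\int\varphi(x)\,\Delta f\,\Delta h\,d\nu\\
&+\sum_{j,k}\int\varphi\,\partial_jf\,\partial_kh\,db_{jk}.
\end{split}
\end{equation}
The traces $\tr H_n(f_1)^*H_n(f_2)H_n(f_3)^*H_n(f_4)$ converge to the same traces
for $M$. The limit of $\Lambda_{M_n}(f)$ is the right side of (4) with
$a={\rm Re}\,b$.}
\medskip

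\noindent{\bf Proof} Every bounded sequence of operators $X_n$ acts on the
ultraproduct of the spaces $\HH_n$. We denote the resulting operator by $X$. This
defines $P$ and a representation $\pi$ of $C(\Rh)$.

Suppose that $\|X_n\|_2$ is bounded. The first $m$ terms of the singular value
decomposition approximate $X_n$ in norm up to $O(m^{-1/2})$. Hence the $k$-th
singular value of $X$ is the limit of that of $X_n$. It follows that
$\|X\|_2\le\lim\|X_n\|_2$. Equality holds if $\|X_n\|_1$ is bounded, by dominated
convergence. In particular the commutators $[P,\pi(f)]$ are Hilbert--Schmidt, and
the claim about four factors follows by polarization. We obtain $M$ by restricting
to a separable subspace that is invariant under $P$ and $\pi$ and contains the ranges
of these commutators.

On sequences $X_n=P_n^\perp X_nP_n$ with $\|X_n\|_2$ bounded, consider the
non-negative form
$$\langle X,Y\rangle=\lim\tr X_n^*Y_n-\tr X^*Y .$$
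Let ${\cal N}$ be the associated Hilbert space. Sequences bounded in trace norm
vanish in ${\cal N}$. Right multiplication by $T_n(\varphi)$ and left multiplication
by $P_n^\perp\varphi P_n^\perp$ are commuting self-adjoint operators on ${\cal N}$, of
norm at most $\|\varphi\|_\infty$. They are multiplicative in $\varphi$, because
$T_n(\varphi\psi)-T_n(\varphi)T_n(\psi)=H_n(\varphi)^*H_n(\psi)$ is bounded in trace
norm, and likewise on the left. So they have a joint spectral measure
${\sf E}(dx,dy)$ on $\Rh\times\Rh$, and they act as $\varphi(x)$ and $\varphi(y)$
respectively.

Let $\delta f\in{\cal N}$ be the class of the sequence $H_n(f)$. Inserting
$P_n+P_n^\perp$ between $f$ and $h$ gives
\begin{equation}
\delta(fh)=h(x)\,\delta f+f(y)\,\delta h .
\end{equation}
Exchanging $f$ and $h$ we get $\Delta h\,\delta f=\Delta f\,\delta h$. Therefore the
measures $(\Delta f)^{-2}\langle\delta f,{\sf E}(\cdot)\delta f\rangle$ on the sets
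$\{\Delta f\ne0\}$ are restrictions of a single measure $\nu$. Off the diagonal we
have $\langle\delta f,{\sf E}(\cdot)\delta h\rangle=\Delta f\,\Delta h\,\nu$.

On the diagonal (11) is the ordinary Leibniz rule. Writing $f=f\chi$, with $\chi=1$
on the support of $f$, we see that the diagonal part of $\delta f$ is carried by
this support. Let $\chi=1$ near a compact set $B$. Applying the last remark to
$\chi-\chi^2$ shows that $\delta\chi=0$ on the diagonal over $B$. So
$\delta f=\sum_j\partial_jf\,\delta(\chi x_j)$ there, whenever $f$ is a polynomial
near $B$. The same holds for all $f\in\D$, since $\delta$ is continuous in the $C^1$
norm by (7). Define $b_{jk}=\langle\delta(\chi x_j),{\sf E}(\cdot)\delta(\chi x_k)\rangle$
on the diagonal over $B$. Then (10) is the spectral formula for
$\langle\delta f,\varphi(x)\delta h\rangle$.

Right multiplication by $T_n(e^{tf})^{-1}$ acts on ${\cal N}$ as $e^{-tf(x)}$. Hence
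the integrand of (6) for $M_n$ converges to that for $M$ plus
$\int(e^{t\Delta f}-1)\Delta f\,d\nu+t\,a[f]$. The convergence is uniform in $t$ by
equicontinuity, and we integrate. \hfill$\dashv$
\medskip

This proves (4). Write $b=a-\frac i{4\pi}\Sigma$ with $\Sigma$ real and
antisymmetric. Then (3) holds, since $\bar b\ge0$. As $\omega_{M_n}=0$, the left
side of (10) with $\varphi=1$ is real. Its imaginary part, together with
$\omega_M(f,h)=-2i\,{\rm Im}\,\tr H(f)^*H(h)$, gives (2). It remains to show that
$\Sigma$ is integer rectifiable. We may assume $d\ge2$.

For a map $v:\R^d\to\R^3$ put $v_s=v(\cdot-s)$ and
$$\beta_{jk}(v)=\frac1{8\pi}\,v\cdot(\partial_jv\times\partial_kv),\qquad
\deg_\Sigma v=\sum_{j,k}\int\beta_{jk}(v)\,d\Sigma_{jk}.$$
If $|v|=1$ and $\Sigma$ is a plane, this is the usual degree. The integer in the next
lemma is a version of the Bott index ([EL]).
\medskip

\noindent{\bf Lemma 3} {\it Let $v:\R^d\to S^2$ be constant outside a compact set,
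with $\nabla v\in L^2$. Then for almost every $s\in\R^d$, with an absolute constant
$C$,}
\begin{equation}
\dist(\deg_\Sigma v_s,\Z)\le C\int|\Delta v_s|^2dJ .
\end{equation}

\noindent{\bf Proof} Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For any
module and any $w:\Rh\to\R^3$ with $|w|\le1$ put
$$Y(w)=\sum_\alpha T(w_\alpha)\otimes\sigma_\alpha,\qquad
G(w)=\sum_{\alpha,\alpha'}H(w_\alpha)^*H(w_{\alpha'})\otimes\sigma_\alpha\sigma_{\alpha'} .$$
Then $\|Y\|\le1$, $0\le G\le1$ and $\tr G=\int|\Delta w|^2dJ$. If $|w|=1$, then
$G=1-Y^2$.

For the determinantal module $M_n$, the operator $Y_n=Y_n(v_s)$ differs from the
involution $Y_n(v(\infty))$ by a trace class operator of trace zero. By (A2),
$\tr({\rm sgn}\,Y_n-Y_n)$ is therefore an even integer (we put ${\rm sgn}\,0=1$). On
$[-1,1]$ we have ${\rm sgn}\,y-y=\frac12y(1-y^2)+O((1-y^2)^2)$. Hence
\begin{equation}
\dist\bigl(\tfrac14\tr Y_nG_n,\Z\bigr)\le C\,\tr G_n^2 .
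\end{equation}

Let $w$ be smooth and constant outside a compact set. Lemma 2 gives, at the
argument $w_s$,
\begin{equation}
\tfrac14\tr Y_nG_n\to\tfrac14\tr YG+\deg_\Sigma w_s,\qquad\tr G_n^2\to\tr G^2 .
\end{equation}
Indeed, the trace of a product of three Pauli matrices is $2i$ times the
antisymmetric symbol, so the contributions of $\nu$ and $a$ vanish. By
equicontinuity the convergence is uniform for $s$ in a ball $B$.

We claim that (14) holds for $w=v$ in $L^1(B,ds)$. Let $v^m$ be mollifications of
$v$. It suffices to show that every term in (14) for $v^m$ tends to the same term
for $v$ in $L^1(B)$, uniformly in $n$. For the degree this holds because
$\beta(v^m)\to\beta(v)$ in $L^1$. Next, for every $\varphi\in H^1(\R^d)$,
\begin{equation}
\int|\Delta\varphi_s(x,y)|^2ds\le4\|\varphi\|_{H^1}^2\min(1,|x-y|^2).
\end{equation}
With (7) this gives $\int_B\|G_n(v_s)-G_n(v^m_s)\|_1ds\to0$ uniformly in $n$. It
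remains to consider $\int_B|\tr Y_n(v_s-v_s^m)G_n(v_s)|\,ds$. At a uniformly small cost
we may replace $G_n(v_s)$ by $G_n(v^k_s)$ with $k$ fixed, and then by a step function
of $s$. For a constant operator $G_0$ the integral is at most
$C\|v-v^m\|_{L^1}\|G_0\|_1$, by Fubini's theorem. The same estimates apply to $M$,
and the claim is proved.

Passing to the limit in (13), and using $|\tr YG|\le\tr G$ and $\tr G^2\le\tr G$, we
obtain (12). \hfill$\dashv$
\medskip

\noindent{\bf Lemma 4} {\it The current $\Sigma$ is integer rectifiable.}
\medskip

\noindent{\bf Proof} We argue through projections and densities, in the spirit of
the rectifiability criteria of [F] and [AK].

{\it Step 1.} For a $C^1$ map $p:\R^d\to\R^2$ let
$\Sigma_p=\sum_{j,k}\partial_jp_1\,\partial_kp_2\,\Sigma_{jk}$. We claim that
\begin{equation}
\Sigma_p(A)=0\quad\text{if $A$ is compact and $p(A)$ has area zero.}
\end{equation}
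By (7), the identity (2) extends to compactly supported $C^1$ functions. Let
$\Phi:\R^d\to\R^2$ be a compactly supported $C^1$ map. Apply (2) to polynomials in
$\Phi$, and (A5) to $T(\Phi_1),T(\Phi_2)$. Since $T$ is multiplicative modulo the
trace class, we find that the image of $\Sigma_\Phi$ under $\Phi$ is absolutely
continuous.

Choose $\chi\in\D$ equal to $1$ near $A$. Choose $0\le\zeta\in\D$ that vanishes on
$A$ and is positive on the rest of the support of $\chi$. Put $\Phi=\chi p+t\zeta$,
where $t\in\R^2$. By Fubini's theorem the set $\{\zeta>0\}\cap\Phi^{-1}(p(A))$ is
$|\Sigma|$-null for almost every $t$. On $\{\zeta=0\}$ the measure $\Sigma_\Phi$
equals $\Sigma_p|_A$. Thus $\Sigma_p(A)=\Sigma_\Phi(\Phi^{-1}(p(A)))=0$.

{\it Step 2.} Let $\Sigma'$ be the restriction of $\Sigma$ to the set $Z$ of points
$x$ at which $|\Sigma|(B(x,r))=o(r^2)$ as $r\to0$. We claim that $\Sigma'=0$.

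Write $x=(x',x'')\in\R^2\times\R^{d-2}$. Let $v^0:\R^2\to S^2$ be smooth, of degree
one, and constant outside the unit disc. Put $v(x)=v^0(x'/(1-|x''|))$ for
$|x''|<1$, and $v=v^0(\infty)$ elsewhere. Then $v$ is locally Lipschitz away from
$\{x'=0,\ |x''|=1\}$, and $\nabla v\in L^2$. Its degree is one on the planes
$x''={\rm const}$ with $|x''|<1$. Its degree is zero on almost every plane parallel
to another coordinate plane, since such a plane can be moved to infinity without
meeting the singular set. So $\int\beta_{12}(v)\,dx>0$, and $\int\beta_{jk}(v)\,dx=0$
for $\{j,k\}\ne\{1,2\}$.

Let $X_r(s)$ be the degree, and $e_r(s)$ the integral on the right side of (12), for
the map $v((\cdot-s)/r)$. Fix a ball $B$, a larger concentric ball $B'$, and put
$\|F\|_{(r)}=r^{2-d}\int_B|F|\,ds$. By (15) and dominated convergence,
\begin{equation}
\|e_r\|_{(r)}\le C\int_{B'\times\Rh}\min(r^2,|x-y|^2)\,dJ\to0\qquad(r\to0).
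\end{equation}
Let $X'_r$ be the contribution of $\Sigma'$ to $X_r$. The measures
$r^{2-d}X_r'(s)\,ds$ converge weakly to a positive multiple of $\Sigma'_{12}$. We
show that $\|X'_r\|_{(r)}\to0$.

Fix $\eta>0$. Choose compact sets $A\subset Z$ and $A'\subset\R^d\setminus Z$ that
carry all but $\eta$ of $|\Sigma|(B')$, and such that the convergence defining $Z$ is
uniform on $A$. Split $\beta(v)$ into a bounded part and a part of $L^1$ norm less
than $\eta$, both supported in the unit ball. Let $X^0_r$ be the contribution of $A$
and of the bounded part. Then $\|X_r'-X_r^0\|_{(r)}\le C\eta$. The function $X_r^0$
tends to zero uniformly and vanishes outside the $r$-neighborhood $A_r$ of $A$. For
small $r$ the set $A'$ does not contribute on $A_r$, so
$\|(X_r-X_r^0)1_{A_r}\|_{(r)}\le C\eta$. By (12), almost everywhere on $A_r$,
$$|X_r^0|=\dist(X^0_r,\Z)\le Ce_r+|X_r-X_r^0| .$$
Hence $\limsup\|X_r'\|_{(r)}\le C\eta$, and $\Sigma'_{12}=0$. The other components
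vanish by permuting the coordinates.

{\it Step 3.} The complement of $Z$ has $\sigma$-finite ${\cal H}^2$ measure ([Ma],
Theorem 6.9). It is therefore covered by countably many $C^1$ surfaces and countably
many purely unrectifiable sets of finite ${\cal H}^2$ measure. By the
Besicovitch--Federer theorem ([Ma], Theorem 18.1), almost every orthogonal
projection of a set of the second kind on a plane has area zero. So (16) shows
that $\Sigma$ vanishes on these sets, and also on all ${\cal H}^2$-null sets. Apply
(16) to $p=(h,x_k)$, where $h$ vanishes on one of the surfaces. This shows that
$\Sigma$ is tangent to the surface. Thus $\Sigma$ has the required form, with some
real multiplicity $\theta$.

Let $S_0$ be a compact piece of one of the surfaces. By (17),
$$\int_{S_0}\int_{|s|<1}e_r(z+rs)\,ds\,d{\cal H}^2(z)\le C\|e_r\|_{(r)}\to0 .$$
So, along a sequence $r\to0$, the inner integral tends to zero for almost every $z$.
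For $|\Sigma|$-almost every $z$, the dilations of $\Sigma$ about $z$ have locally
bounded mass and converge weakly to $\theta(z)$ times the tangent plane. Hence
$X_r(z+rs)$ converges in $L^1(ds)$ to $\theta(z)$ times the degree of $v_s$ on this
plane. After a permutation of the coordinates the plane is a graph over $x'$, and
then this degree is $\pm1$ for small $s$. Now (12) gives $\theta(z)\in\Z$.
\hfill$\dashv$
\medskip

The proof of Theorem 1 is complete.\hfill$\Box$

\section{Proof of Theorem 2}

Let $\LL$ be the closure, for pointwise convergence on $\D$, of the set of functionals
$\log{\bf E}\,e^{\xi(f)}$ of determinantal fields. Independent unions show that $\LL$ is
closed under addition.

Every $\Lambda\in\LL$ comes from a determinantal limit. Indeed, multiply the
functions $\varphi_j$ of Lemma 1 by a small constant. Then (7)--(9) give
$$|\Lambda(f)-\Lambda(h)|\le C_{B,R}\,\Lip(f-h)\sum_j\Lambda(\varphi_j)$$
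for $f,h$ supported in $B$ with Lipschitz constants at most $R$. This inequality
holds throughout $\LL$. So a sequence that converges to $\Lambda$ on a suitable
countable set converges on $\D$. Convergence of Laplace transforms implies
convergence in distribution. It is thus enough to prove that the right side of (4)
belongs to $\LL$.

The first two terms do. A single particle that sits at $y$ with probability
$\lambda/m$, and otherwise at $x$, is determinantal (a particle at $\infty$ is
absent). Taking $m\to\infty$ independent copies gives
$\lambda(e^{\Delta f}-1-\Delta f)(x,y)$. Taking $y=x+\varepsilon u$ and
$\lambda=\varepsilon^{-2}$ gives in the limit $\frac12(u\cdot\nabla f(x))^2$. General
$\nu$ and $a$ are reached by approximation with atomic measures.

The third term need not belong to $\LL$ by itself. We shall move the module to the
faces, then to the edges, and then to the vertices of a cubical lattice, adding
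loops to cancel the indices that stand in the way. The scheme is modelled on the
deformation theorem of Federer and Fleming ([F]) and on the making of holes in the
spectrum in proofs of Lin's theorem ([FR]).

We make two preliminary remarks. First, if $\Sigma$ is rectifiable, then (2) extends
to compactly supported Lipschitz functions. To see this, mollify. The left side
converges by Lemma 1, and the right side by weak continuity of Jacobians on each
surface.

Second, for a set $I$ and a mesh size $\eta$ put
$$e_I^2=\int_{I\times\Rh}\min(1,|x-y|^2/\eta^2)\,dJ .$$
Suppose that $\pi$ is changed to $\pi'$ on the spectral subspaces of disjoint lattice
cells $I$ of size $\eta$, each being moved to its boundary. Let $D_I(f)$ be the part of
$\pi'(f)-\pi(f)$ on the subspace of $I$. Suppose that
\begin{equation}
\|D_I(f)\|\le C\eta\,\Lip(f),\qquad\|[P,D_I(f)]\|_2\le C\eta\,e_I\,\Lip(f).
\end{equation}
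Over the cells that meet a given ball, $\sum_I\eta^2e_I^2\to0$ as $\eta\to0$, as in
(17). By (A4) and (6), $M'=(\HH,\pi',P)$ is a module and $\Lambda_{M'}\to\Lambda_M$.

We extend $\omega$ to all operators whose commutators with $P$ are Hilbert--Schmidt by
$$\omega(X,Y)=\tr(PYP^\perp XP-PXP^\perp YP).$$
For unitary $U$, (A2) gives $\omega(U^*,U)=-{\rm ind}\,PUP$. Suppose that $\pi$ is
carried by the closed edges of a cubical lattice and the point $\infty$. For an
oriented open edge $I$ with affine parameter $t\in(0,1)$, let $U_I=e^{2\pi it}$ on $I$
and $U_I=1$ elsewhere. The integer $\omega(U_I^*,U_I)$ is the {\it flux} through $I$.
\medskip

\noindent{\bf Lemma 5} {\it Let $M$ be carried by the edges of a lattice and $\infty$.
Suppose that the flux vanishes through every edge whose closure meets a closed ball
$B$. Then $\Lambda_M$ can be approximated by elements of $\LL$ on any finite set of
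test functions supported in $B$.}
\medskip

\noindent{\bf Proof} Subdivide the edges into segments $I$ of length $\eta$, and
consider those whose closure meets $B$. Their fluxes vanish by homotopy invariance
of the index. Fix such an $I$, and write $X\approx Y$ if $\|X-Y\|_2\le Ce_I$. For
$U=U_I$ we have $[P,U]\approx0$. Both diagonal blocks of $U$ have index zero. By (A2)
there is a unitary $V\approx U$ that commutes with $P$.

Put $t=0$ outside $I$, and regard functions of $t\in[0,1)$ as functions on the
circle. Let $\varphi=1_{t>1/2}-t$ and $\psi=t(1-t)$. Then $\varphi=\psi\tilde\varphi$
with $\tilde\varphi$ bounded, while $\psi$ and $t\psi$ are Lipschitz on the circle. By
(A1), $\varphi(V)\approx\psi(U)\tilde\varphi(V)$. Hence
$\varphi(V)\approx1_I\varphi(V)1_I$ and $t\,\varphi(V)\approx(t\varphi)(V)$. For
$F_0=t+1_I\varphi(V)1_I$ it follows that
$$F_0^2-F_0\approx(-\psi+2t\varphi+\varphi^2-\varphi)(V)=0 .$$
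Let $F$ be the spectral projection of $F_0$ for $(\frac12,\infty)$. Then $F\le1_I$ and
$F\approx F_0$. Thus $F-t\approx\varphi(V)$, and $[P,F-t]\approx0$.

Move the range of $F$ to the end $q$ of $I$, and the range of $1_I-F$ to its beginning
$p$. Then $D_I(f)$ is the sum of $(f(q)-f(p))(F-t)$ and a function on $I$ that vanishes
at both ends and has Lipschitz constant at most $2\,\Lip(f)$. So (18) holds.

In the new module every vertex in $B$ is isolated, so its spectral projection
commutes with $P$ up to a Hilbert--Schmidt operator. Move everything except these
vertices to $\infty$. This does not affect test functions supported in $B$. All
$\pi(f)$ are now polynomials in one self-adjoint operator $A$, with $[P,A]$
Hilbert--Schmidt. By (A6) there are finite rank projections $P_m\uparrow P$ with
$\|[P_m,PAP]\|_2\to0$. Then $[P_m,\pi(f)]\to[P,\pi(f)]$ in Hilbert--Schmidt norm. By
(6), the functionals of the modules $(\HH,\pi,P_m)$ converge to that of
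$(\HH,\pi,P)$. Each of them is the functional of a determinantal field. For $E$ take the
union of orthonormal bases of the spectral subspaces of the vertices, and for $K$
the compression of $P_m$ to $\ell^2(E)$. \hfill$\dashv$
\medskip

For $d=1$ we have $\omega_M=0$, and Lemma 5 finishes the proof. From now on $d\ge2$.
\medskip

\noindent{\bf Lemma 6} {\it Let $M$ be carried by the closed two-dimensional faces of
a lattice and $\infty$. Suppose that (2) holds, where $\Sigma$ is given by an
integrable integer-valued density $g$ on each oriented face. Then
$$\Lambda_M(f)+c\int|g|\,|\nabla_{\!\rm tan}f|^2\,d{\cal H}^2$$
belongs to $\LL$, where $c$ is an absolute constant.}
\medskip

\noindent{\bf Proof} Subdivide the faces into open squares $Q$ of side $\eta$.

{\it Step 1: making a hole.} Fix $Q$, with a complex coordinate $w$ vanishing at its
center, and write $X\approx Y$ if $\|X-Y\|_2\le Ce_Q$. On $Q$ put
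$$z_Q=\sin\bigl(\min(\pi/2,\,2\pi|w|/\eta)\bigr)\frac w{|w|},\qquad
s_Q=\sqrt{1-|z_Q|^2} .$$
Outside $Q$ put $z_Q=1$ and $s_Q=0$. Then $s_Q$ vanishes outside the disc
$Q_0=\{|w|<\eta/4\}$.

Let $\KK=\HH\oplus\HH_0$, with the projection $P\oplus P_0$, where $P_0$ has infinite
rank and corank. Add $\KK$ to the module, placing all of it at the center of $Q$. This
changes none of $\Lambda,\omega,J$. We keep the letter $P$ for all the projections.
The map $V\phi=(z_Q\phi,s_Q\phi,0)$ is an isometry from $\HH$ to $\HH\oplus\KK$. The
entries of $R=1-VV^*$ are functions that are constant outside $Q_0$ and have Lipschitz
constants at most $C/\eta$. So $[P,R]\approx0$.

Let $R_1$ be the spectral projection of $PRP+P^\perp RP^\perp$ for $(\frac12,1]$. It
commutes with $P$, its range contains $\HH_0$, and $R_1\approx R$. By (A2), the index
of $R:{\rm Ran}\,R_1\to{\rm Ran}\,R$ is $O(e_Q^2)$. We make it zero by removing from
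${\rm Ran}\,R_1$, or adding to it, that many eigenvectors of $P$. (Adding is possible
because the cokernel lies in $\ker R_1$.) We still have $R_1\approx R$. By (A2) there
is a unitary $W:{\rm Ran}\,R_1\to{\rm Ran}\,R$ with $WR_1\approx R_1$. On both $\KK$ and
${\rm Ran}\,R_1$ the projection $P$ has infinite rank and corank. So there is a unitary
$W_0:\KK\to{\rm Ran}\,R_1$ that intertwines $P$.

The row $u=(V,\ WW_0)$ is a unitary operator on $\HH\oplus\KK$. It coincides with $z_Q$
on the spectral subspace of the complement of $Q_0$. Thus
\begin{equation}
u=z_Q+Z_Q,\qquad Z_Q=1_{Q_0}Z_Q1_{Q_0},\qquad[P,Z_Q]\approx0 .
\end{equation}
Let $\rho$ be the radial projection of the unit circle on $\partial Q$. On the spectral
subspace of $Q$ put $\pi'(f)=f(\rho(u))$.

We check (18). Let $\chi=1$ on $Q_0$, $\chi=0$ for $|w|\ge\eta/3$, and
$\Lip(\chi)\le C/\eta$. Then $\chi$ commutes with $u$, and (19) gives
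$[\chi P\chi,u]\approx0$. The function $F=f\circ\rho-f(0)$ and its Lipschitz constant
are at most $C\eta\,\Lip(f)$. By (A1),
$\|[P,\chi F(u)\chi]\|_2\le C\eta\,e_Q\Lip(f)$. The remaining part of $D_Q(f)$ is the
function $(1-\chi^2)F(w/|w|)-f+f(0)$. It vanishes on $\partial Q$ and has Lipschitz
constant at most $C\,\Lip(f)$. This proves (18).

Doing this in all squares, we obtain a module $M'$ carried by the edges of the finer
lattice, and $\Lambda_{M'}\to\Lambda_M$ as $\eta\to0$.

{\it Step 2: the fluxes of $M'$.} Put $n_Q=g_Q+\delta_Q$, where
$$g_Q=\frac1\pi\int_Q{\rm Jac}(z_Q)\,g,\qquad
\delta_Q=\omega\bigl((\chi z_Q+Z_Q)^*,\chi z_Q+Z_Q\bigr)-\omega(\chi\bar z_Q,\chi z_Q).$$
Here $g_Q$ is an average of $g$ with a probability density bounded by $C\eta^{-2}$, and
$|\delta_Q|\le Ce_Q^2$. Hence, on every face,
\begin{equation}
\sum_Qn_Q1_Q\to g\quad\text{in }L^1 .
\end{equation}
We claim that the flux through an edge $I$ is $\sum\pm n_Q$, where the sum is over the
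squares adjacent to $I$, taken with their incidence signs.

Extend $U_I$ from the edges to a Lipschitz function $y$ on the faces as follows. On
squares not adjacent to $I$ put $y=1$. On the boundary of an adjacent square $U_I$ has
winding number $\pm1$. There we may put $y=z_Qe^{i\alpha}$ or $y=\bar z_Qe^{i\alpha}$,
with a real Lipschitz function $\alpha$ that vanishes for $|w|\le\eta/3$. Let $Y$ be the
unitary operator obtained from $\pi(y)$ by adding $Z_Q$ or $Z_Q^*$, respectively, for
each adjacent square.

On the subspace of an adjacent square, $Y=u^{\pm1}e^{i\pi(\alpha)}$ and
$\pi'(U_I)=u^{\pm1}e^{i\pi'(\alpha)}$. Elsewhere the two operators agree. The operators
$\pi(\alpha)$ and $\pi'(\alpha)$ commute, and $[P,D_Q(\alpha)]$ is Hilbert--Schmidt by
(18). So multiplication by $e^{itD_Q(\alpha)}$, $0\le t\le1$, joins $Y$ to $\pi'(U_I)$
without changing the index. The flux therefore equals $\omega(Y^*,Y)$. By (A3) this is
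$\omega(\bar y,y)+\sum\pm\delta_Q$. By (2),
$\omega(\bar y,y)=\frac1\pi\int{\rm Jac}(y)\,g=\sum\pm g_Q$, because the Jacobian
vanishes where $|y|=1$. The claim is proved.

{\it Step 3: adding loops.} Fluxes are integers. So all the numbers $n_Q$ in one face
$F$ are congruent modulo $1$ to some $c_F\in[-\frac12,\frac12]$. Since $g$ is
integer-valued, (20) shows that $c_F\to0$. Fix a closed ball $B$, and take $\eta$ so
small that $|c_F|<1/2d$ for all faces that meet $B$. For each square $Q$ of these faces,
add to $M'$ exactly $|n_Q-c_F|$ copies of the loop $M_\rho$ on $\partial Q$. Orient them
against the sign of $n_Q-c_F$. By (5), the flux through an edge meeting $B$ becomes
$\sum\pm c_F$. This is an integer of modulus less than one, so it is zero, and Lemma 5
applies.

By (5) and the symmetry of the square, each loop contributes
$c\eta^2|\nabla_{\!\rm tan}f|^2+O(\eta^3)$, with the gradient taken at the center of $Q$.
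It remains to let $\eta\to0$ and use (20). \hfill$\dashv$
\medskip

Now let $(a,\nu,M)$ be admissible, with current $\Sigma$. Let $A$ be the density of $a$
with respect to ${\cal H}^2|_S$. Testing (3) on vectors $p+ip'$ gives, almost
everywhere on $S$,
\begin{equation}
A(p,p)+A(p',p')\ge\frac\theta{2\pi}\,
\bigl|(p\cdot\tau)(p'\cdot\tau')-(p\cdot\tau')(p'\cdot\tau)\bigr| .
\end{equation}
Minimize $A(p,p)$ over the normal component of $p$. By (21), the resulting form on the
tangent plane has determinant at least $(\theta/4\pi)^2$. So there is a measurable
field of linear maps $L$ from $\R^2$ to the tangent plane, preserving area and
orientation, with $A(p,p)\ge\frac\theta{4\pi}|L^*p|^2$. Put
$$a_0[f]=\frac1{4\pi}\int_S\theta\,|L^*\nabla f|^2\,d{\cal H}^2 .$$
Since $a-a_0\ge0$, it suffices to prove that $\Lambda_M+\frac12a_0\in\LL$.

Fix finitely many test functions supported in a ball $B$, a larger concentric ball
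$B'$, and $\kappa>0$. Split $S$ into disjoint Borel subsets of $C^1$ surfaces. Around a
point $x$ of one of these subsets, consider the disc on the surface that lies over the
tangent ellipse $\{x+rL\zeta:|\zeta|\le1\}$. Parametrize its boundary $\gamma$ by
$\zeta$. As $r\to0$,
$$Q_\gamma(f)=\frac{r^2}4|L^*\nabla f(x)|^2+o(r^2),$$
and the area of the disc is $\pi r^2+o(r^2)$. Apply Vitali's covering theorem, on each
surface, to these discs at Lebesgue points of the densities of $\Sigma$ and $a_0$. We get
finitely many oriented discs $S_i$, with boundaries $\gamma_i$ and integer
multiplicities $\theta_i$, with two properties. The current
$\Sigma_1=\Sigma-\sum\theta_iS_i$ has mass less than $\kappa$ in $B'$. For our test
functions, $|\sum\theta_iQ_{\gamma_i}(f)-a_0[f]|<\kappa$.

Let $M_1$ be the direct sum of $M$ and $\theta_i$ reversed copies of each loop
$M_{\gamma_i}$. By (5) and Stokes' theorem, $M_1$ and $\Sigma_1$ satisfy (2). Also
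$\Lambda_{M_1}$ is within $\kappa$ of $\Lambda_M+\frac12a_0$ on our test functions. For
$d=2$ we now apply Lemma 6 to $M_1$ and let $\kappa\to0$.

For $d\ge3$ we first move $M_1$ to the faces of a lattice. On the cube $[-1,1]^d$ let
$m(x)$ be the third smallest of the numbers $|x_j|$. Let $\Phi_j(x)$ be the number
$x_j/m(x)$, truncated to $[-1,1]$. Where $m=0$, let $\Phi(x)$ be a vertex. Then $\Phi$
takes values in the two-dimensional faces. Transfer $m$ and $\Phi$ to all cubes of a
lattice of mesh $\varepsilon$, with a uniformly random shift. Both are continuous across
the walls of the cubes where $m>0$. We have
\begin{equation}
|\Phi(x)-x|\le C\varepsilon,\qquad|\Phi(x)-\Phi(y)|\le C\,\frac{|x-y|}{m(x)},\qquad
{\bf E}\,m(x)^{-2}\le C .
\end{equation}
The last bound holds because ${\bf P}(m(x)<t)\le Ct^3$.

For almost every shift, $m(x)^{-2}$ is integrable over compact sets of $x$ against both
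$|\Sigma_1|$ and $\min(1,|x-y|^2)J_1$, where $J_1$ is the measure of Lemma 1 for $M_1$.
So $f\mapsto\pi(f\circ\Phi)$ defines a module $M_2$. By the area formula, the image
$\Sigma_2$ of $\Sigma_1$ under $\Phi$ has an integrable integer density on each face.

The pair $M_2,\Sigma_2$ satisfies (2). To see this, apply (2) for $M_1$ to
$f\circ\Phi_r$ and $h\circ\Phi_r$, where
$\Phi_r(x)=x+\min(1,m(x)/r)(\Phi(x)-x)$. These maps are Lipschitz and satisfy (22)
uniformly in $r$. Let $r\to0$ and use dominated convergence.

By (22), the mean mass of $\Sigma_2$ in $B$ is at most $C\kappa$ for small $\varepsilon$,
and
$${\bf E}\,N(f\circ\Phi-f)^2\le C\int_{B'\times\Rh}\min(\varepsilon^2,|x-y|^2)\,dJ_1\to0 .$$
By (9) and Markov's inequality we can choose $\varepsilon$ and the shift so that
$|\Sigma_2|(B)\le C\kappa$ and $|\Lambda_{M_2}-\Lambda_{M_1}|<\kappa$ on our test
functions. Lemma 6, applied to $M_2$, now gives an element of $\LL$ that is within
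$C\kappa$ of $\Lambda_M+\frac12a_0$ on these functions. Here $C$ does not depend on
$\kappa$.

The proof of Theorem 2 is complete.\hfill$\Box$

\section{Proofs of Theorems 3 and 4}

We begin with Theorem 3. If the statistics converge, their variances are bounded, as in
Section 2. Take the dilation of $K_n$ with $\pi_n(\varphi)=\varphi(f_n)\oplus\varphi(0)$.
This is a module over $\R^1$, and $N_n(\varphi)$ is bounded by (A1). Apply Lemma 2 to the
functions $t\varphi$, where $\varphi(x)=x$ on a large interval. We get the stated formula,
with $A=\pi(\varphi)$ and with $\lambda$ the image of $\nu$ under $\Delta\varphi$.

Conversely, the pair $(A,P)$ is a module over $\R^1$. It has $\omega=0$, because
$T(p(A))-p(T(A))$ is trace class for polynomials $p$. Apply Theorem 2 with
$a=\sigma^2\delta_0$ and $\nu=\delta_0\otimes\lambda$, and put $f_n=\varphi\circ\iota_n$.
This proves Theorem 3.\hfill$\Box$
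\medskip

In Theorem 4, sufficiency follows from (5) and Theorem 2. For necessity, let
$(a',\nu,M)$ be an admissible triple that represents the Gaussian process. By Theorem 3,
$t\mapsto\Lambda_M(tf)$ is the logarithm of the Laplace transform of a probability law.
By Cram\'er's theorem, every convolution factor of a Gaussian law is Gaussian. So $\nu=0$
and $\Lambda_M(f)=\frac14\int(\Delta f)^2dJ$.

The local and jump parts of the covariance are determined uniquely. One finds $J$ on
$\R^d\times\R^d$ by testing on functions with disjoint supports, and then on
$\R^d\times\{\infty\}$ by taking one function equal to $1$ near the support of the other.
Hence $a'=a$, and $J$ is the measure of the loop $M_\gamma$.

By Lemma 1, the part of $M$ that lies off the curve, or at any single point, is a direct
summand on which $P$ commutes with $\pi$. We discard such summands and regard $M$ as a
module on the unit circle $\{|z|=1\}\subset\C$. Apply (A5) to the real and imaginary parts
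of $T(z)$. We have $\omega_M(f,h)=0$ whenever $f$ vanishes near the circle. So the function
$g$ in (A5) equals a constant $m$ in the disc and vanishes outside. Thus
$\omega_M=m\,\omega_{M_\gamma}$. The number
$m=\omega_M(\bar z,z)=\|H(\bar z)\|_2^2-\|H(z)\|_2^2$ is an integer, and
$|m|\le\|[P,z]\|_2^2=1$.

Suppose that $m=0$. For $0<r<1$ let $b_r=(z-r)/(1-rz)$. As in the loop,
$\|[P,b_r]\|_2^2=1$. Since $m=0$, we get $\|H(b_r)\|_2^2=\|H(\bar z)\|_2^2=\frac12$. Write
$b_r\bar z=e^{if_r}$ with $f_r$ real. Then $Q_\gamma(f_r)=\sum_{k\ge1}r^{2k}/k$. The
determinant in (1) for the function $tf_r$ is entire in $t$, and equals
$e^{t^2Q_\gamma(f_r)/2}$. Taking its squared modulus at $t=i$, we obtain
\begin{equation}
\det\bigl(1-H(b_r\bar z)^*H(b_r\bar z)\bigr)=e^{-Q_\gamma(f_r)}=1-r^2 .
\end{equation}
On the other hand,
$$H(b_r\bar z)=H(b_r)T(\bar z)+P^\perp b_rP^\perp H(\bar z).$$
As $r\to1$, both $b_r$ and its adjoint tend strongly to $-1$. So the first term and its
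adjoint tend strongly to zero. The second term tends in norm to the compact operator
$-H(\bar z)$. The two terms are therefore asymptotically orthogonal, and
$\limsup\|H(b_r\bar z)\|^2\le\frac12$. Since $\|H(b_r\bar z)\|_2$ is bounded, the
determinant in (23) stays away from zero. This is a contradiction.

Thus $m=\pm1$, and (2) says that the boundary of $\Sigma$ is $\pm\gamma$. Condition (3) is
unchanged when $\Sigma$ is replaced by $-\Sigma$, so necessity is proved.

Finally, (21) with $p=\tau$ and $p'=\tau'$ shows that $\sum_ja_{jj}(\R^d)$ is at least the
mass of $\Sigma$ divided by $2\pi$. Equality holds for
$a[f]=\frac1{4\pi}\int_S\theta\,|\nabla_{\!\rm tan}f|^2d{\cal H}^2$, which satisfies (3). A
current of least mass with boundary $\gamma$ exists by the Federer--Fleming compactness
theorem ([F]). This proves Theorem 4.\hfill$\Box$

\section*{Appendix}

We list the facts from operator theory that were used above.
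\medskip

\noindent{\bf (A1)} ([Ki]) {\it If $A,B$ are normal, $X$ is bounded and $F$ is Lipschitz,
then $\|F(A)X-XF(B)\|_2\le\Lip(F)\|AX-XB\|_2$.}
\medskip

\noindent{\bf (A2)} {\it Let $X$ be a contraction between two Hilbert spaces, such that
$1-X^*X$ and $1-XX^*$ are trace class. Then ${\rm ind}\,X=\tr(1-X^*X)-\tr(1-XX^*)$. If the
index is zero, there is a unitary $W$ with $\|W-X\|_2^2\le\tr(1-X^*X)$. A trace class
difference of two orthogonal projections has integer trace.}

The operators $X^*X$ and $XX^*$ have the same eigenvalues in $(0,1)$, which gives the
index formula. If the index is zero, the polar decomposition $X=W|X|$ can be taken with $W$
unitary, and $(1-|X|)^2\le1-|X|^2$. For projections $R,R'$, apply the index formula to
$R':{\rm Ran}\,R\to{\rm Ran}\,R'$.
\medskip

\noindent{\bf (A3)} {\it If $XY=YX=0$, then $\omega(X,Y)=0$.}

Both products of $PXP$ and $PYP$ are trace class, and $\omega(X,Y)$ is the difference of
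their traces. These traces are equal by Lidskii's theorem.
\medskip

\noindent{\bf (A4)} {\it If $D_I=1_ID_I1_I$ for disjoint sets $I$, then
$\|[P,\sum D_I]\|_2^2\le2\sum\|[P,D_I]\|_2^2$.}

Only two terms of the sum contribute to any block of the commutator.
\medskip

\noindent{\bf (A5)} (Helton and Howe [HH], Carey and Pincus [CP]) {\it If $A,B$ are bounded
and self-adjoint and $[A,B]$ is trace class, there is a compactly supported
$g\in L^1(\R^2)$ such that $\tr[p(A,B),q(A,B)]=\frac1{2\pi i}\int g\,dp\wedge dq$ for all
polynomials $p,q$.}
\medskip

\noindent{\bf (A6)} (Weyl and von Neumann) {\it A self-adjoint operator on a separable
Hilbert space is the sum of a diagonal operator and a Hilbert--Schmidt operator.}

\end{document}
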